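\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cH}{\mathcal H}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The existence of cyclic Steiner 2-designs, difference matrices\\ and orthogonal starters in large groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge3$ and let $n$ be sufficiently large. We prove that a cyclic Steiner system $S(2,k,n)$ exists if and only if $n\equiv1$ or $k\pmod{k(k-1)}$. We prove that a group of order $n$ has a difference matrix with $k$ rows if and only if its Sylow $2$-subgroups are trivial or noncyclic; the case $k=3$ is the Hall--Paige conjecture for large groups. We prove that every abelian group of odd order $n$ has $k$ pairwise orthogonal strong starters, and we determine which of these groups have skew starters. We also find the exact size of an optimal $(n,k,1)$ optical orthogonal code, and characterize the systems of pairwise independent linear forms over a large abelian group that can be made simultaneously bijective. All these results follow from one theorem on perfect matchings in sparse hypergraphs.
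\end{abstract}

\section{Introduction}

The difference method in design theory asks for exact partitions of a group by the values of several expressions such as $x-y$ and $x+y$. Existence theorems covering all large admissible orders have been available only for patterns with very few entries. Constructions for larger patterns generally depend on finite fields. We solve several of these problems for patterns of every fixed size. Throughout, $k$ is fixed, and we do not estimate the thresholds $n_0$.

\subsection*{Starters}

A \emph{starter} in an abelian group $G$ of odd order is a partition of $G\setminus\{0\}$ into pairs $\{x,y\}$ whose differences $\pm(x-y)$ cover $G\setminus\{0\}$. It is \emph{strong} if the sums $x+y$ are distinct and nonzero, and \emph{skew} if the elements $\pm(x+y)$ cover $G\setminus\{0\}$. Two starters are \emph{orthogonal} if the translations that carry each pair of the first to the pair of the second with the same difference are distinct and nonzero.

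Wang, Feng, Liu and Sun \cite{WFLS} recently proved Horton's conjecture \cite{Hor} that, with four exceptions, every nontrivial abelian group of odd order has a strong starter. This gives three pairwise orthogonal starters. Larger orthogonal families are known in special groups, notably finite fields \cite{Din,Hor81}. Skew starters exist in $\Z_n$ when $\gcd(n,150)\in\{1,25\}$ \cite{CGZ}, and the obstruction at the prime $3$ in the next theorem goes back to Wallis and Mullin \cite{WM}.

\begin{main}\label{A}
For every $k\ge1$ there is $n_0$ such that every abelian group $G$ of odd order $n\ge n_0$ has $k$ pairwise orthogonal strong starters. If the Sylow $3$-subgroup of $G$ is trivial or noncyclic, they can all be chosen skew. Otherwise $G$ has no skew starter.
\end{main}

\subsection*{Difference families and cyclic designs}

The \emph{differences} of a subset of a group are the elements $xy^{-1}$ with $x\ne y$ in the subset. A \emph{$(G,k,1)$ difference family} is a family of $k$-subsets of $G$ whose differences list each nonidentity element once. A Steiner system $S(2,k,n)$ is \emph{cyclic} if $\Z_n$ acts regularly on its points by automorphisms. An \emph{$(n,k,1)$ optical orthogonal code} is a family of $k$-subsets of $\Z_n$ with no repeated difference.

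The existence problem for cyclic $S(2,k,n)$ was solved for $k=3$ by Peltesohn \cite{Pel} in 1939 and for $k=4$ by Zhang, Feng and Wang \cite{ZFW} in 2022. To our knowledge, it was open for every $k\ge5$, even for large $n$. Wilson \cite{Wil} constructed difference families in all sufficiently large finite fields of admissible order. The optimal size of an optical orthogonal code is known for $k=3,4$ \cite{CSW,ZCF}. For general $k$, Chee \cite{Chee} recently found it up to a factor $1+o(1)$.

\begin{main}\label{B}
For every $k\ge3$ there are $\delta>0$ and $n_0$ with the following property. Let $G$ be a group of order $n\ge n_0$ that is cyclic or has odd order. Let $S=S^{-1}\subseteq\{g:g^2\ne1\}$ with $|S|\ge(1-\delta)n$. Then $S$ is the list of differences, without repetition, of a family of $k$-subsets of $G$ if and only if
\begin{enumerate}
\item $k(k-1)$ divides $|S|$, and
\item if $n$ is even and $k$ is odd, the number of nonsquares in $S$ is divisible by $4$.
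\end{enumerate}
\end{main}

\begin{corollary}\label{cor}
Let $k\ge3$ and let $n$ be sufficiently large in terms of $k$.
\begin{enumerate}
\item A cyclic $S(2,k,n)$ exists if and only if $n\equiv1$ or $k\pmod{k(k-1)}$.
\item Every group $G$ of order $n\equiv1\pmod{k(k-1)}$ has a $(G,k,1)$ difference family.
\item The maximum size of an $(n,k,1)$ optical orthogonal code is $\lfloor (n-1)/(k(k-1))\rfloor$, except that it is one less when $k$ is odd, $n\equiv2\pmod{k(k-1)}$ and $n\equiv4,6\pmod 8$.
\end{enumerate}
\end{corollary}

\subsection*{Difference matrices}

A \emph{$(G,k;1)$ difference matrix} is a $k\times|G|$ matrix $(x_{it})$ over $G$ such that $t\mapsto x_{it}x_{jt}^{-1}$ is a bijection onto $G$ whenever $i\ne j$. It is equivalent to $k-2$ mutually orthogonal orthomorphisms, and it places the Cayley table of $G$ in a set of $k-1$ mutually orthogonal Latin squares.

For $k=3$ existence is the subject of the Hall--Paige conjecture \cite{HP}. This was proved in \cite{Wilcox,Ev,Bray}, and again for large groups in \cite{EMM,MP}. For $k=4$, Ge \cite{Ge} and Pan and Chang \cite{PC} settled the abelian groups other than the cyclic groups of odd order $n$ with $\gcd(n,27)=9$. For larger $k$, and for nonabelian groups with $k\ge4$, we know only of partial results.

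\begin{main}\label{C}
For every $k\ge3$ there is $n_0$ such that a group $G$ of order $n\ge n_0$ has a $(G,k;1)$ difference matrix if and only if its Sylow $2$-subgroups are trivial or noncyclic.
\end{main}

\subsection*{Linear systems}

M\"uyesser \cite[Section 7.3]{Muy} asked which linear systems over an abelian group are \emph{matchable}. The question unifies the abelian Hall--Paige problem and the toroidal queens problem studied by Bowtell and Keevash \cite{BK}. We answer it for pairwise independent systems over large groups.

\begin{main}\label{D}
For every $r\ge3$ there is $n_0$ with the following property. Let $X,G$ be finite abelian groups with $|G|=n\ge n_0$. Let $\ell_1,\dots,\ell_r:X\to G$ be homomorphisms such that $(\ell_i,\ell_j):X\to G^2$ is onto whenever $i\ne j$. The following are equivalent.
\begin{enumerate}
\item Some $n$-subset of $X$ is mapped bijectively onto $G$ by every $\ell_i$.
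\item Whenever $f_1,\dots,f_r:G\to\Q/\Z$ satisfy $\sum_i f_i\circ\ell_i=0$, we have $\sum_i\sum_{g\in G}f_i(g)=0$.
\end{enumerate}
The functions $f_i$ in the second condition are necessarily polynomial maps of degree at most $r-2$.
\end{main}

\subsection*{The method}

Theorem \ref{tiling} below gives conditions under which an integral solution of a perfect matching problem implies an actual solution. It is a result of the kind that Keevash \cite[Section 8]{Kee18} asked for, although it does not cover general $t$-designs.

Several ideas come from earlier work. The scheme of a reserve, an absorber for all its divisible subsets, and a nibble follows Delcourt and Postle \cite{DP}. Passing from an integral absorber to a real one by exchanges follows Keevash \cite{Kee24}. Regularity boosting is from \cite{GKLO}. Sparse templates for absorption are due to Montgomery \cite{Mon}, and were used in groups in \cite{MP}.

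The new ingredients are an integral absorber built from dissociated sets, which needs no description of the divisibility conditions; a general way to realize it by disjoint sets of vertices; and near-linear bounds on the length of integral solutions.

\section{A tiling theorem}

We regard multisets on a finite set $V$ as nonnegative vectors in $\Z^V$, and sets as $0/1$ vectors. We write $[v]$ for a unit vector and $\|\cdot\|$ for the $\ell_1$ norm. A vector \emph{avoids} $F\subseteq V$ if it vanishes on $F$. The terms of a \emph{signed sum} have coefficients $\pm1$ and may repeat. The notation $\Ot(T)$ means at most $T(\log n)^{O(1)}$. Implied constants depend only on the fixed parameters, and $n$ is sufficiently large.

A \emph{system} consists of finite sets $X$ and $V$, a partition of $V$ into \emph{parts} $V_a$, maps $\phi_i:X\to V_{a(i)}$ for $i\in[r]=\{1,\dots,r\}$, and an exceptional set $B\subseteq V$. We assume that $r_a=|\{i:a(i)=a\}|$ is positive for each $a$. The \emph{tiles} are the multisets
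\[
\partial x=\sum_{i=1}^r[\phi_i(x)]\qquad(x\in X).
\]
Let $\Lambda\le\Z^V$ be the lattice they generate. A multiset is \emph{tileable} if it is a sum of tiles, and \emph{divisible} if it lies in $\Lambda$. In particular, a tileable set is a disjoint union of tiles. A real vector $y$ is \emph{balanced} if $r_a^{-1}\sum_{v\in V_a}y(v)$ is independent of $a$. Every tile is balanced.

Consider the following hypotheses, with parameters $n$ and $C$.

\begin{description}
\item[(H1) Independence.] We have $|B|\le C$. For uniform $x\in X$, the variables $\phi_i(x)$ are pairwise independent, and each takes any given value with probability at most $2/n$. There are numbers $\mu_a\in\{1/n,2/n\}$ such that, for all $i$ and $v\in V_{a(i)}\setminus B$,
\[
\Pr(\phi_i(x)=v)=\mu_{a(i)},\qquad \Pr(\partial x\text{ is not a set}\mid\phi_i(x)=v)\le C/n.
\]
\item[(H2) Splitting.] Let $x\in X$ and let $F\subseteq V$ with $|F|\le n/C$. There are multisets $p_1,\dots,p_r,w$ of size at most $C$, avoiding $F$, such that each $[\phi_i(x)]+p_i$ is a tile and both $w$ and $w+\sum_ip_i$ are tileable. If $\partial x$ avoids $B$, we can also make $w+\sum_ip_i$ a set.
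\item[(H3) Switching.] Let $p,p'$ be multisets such that $[v]+p$ and $[v]+p'$ are tiles, and let $|F|\le n/C$. There is a multiset $w$ of size at most $C$, avoiding $F$, such that $w+p$ and $w+p'$ are tileable. If $[v]+p+p'$ is a set avoiding $B$, we can also make $w$ a set.
\item[(H4) Short integral solutions.] Every $y\in\Lambda$ with $\|y\|\le n^2$ is a signed sum of at most $\|y\|(\log n)^C$ tiles.
\item[(H5) Few cosets.] The subsets of $V$ lie in at most $2^{(\log n)^C}$ cosets of $\Lambda$.
\end{description}

\begin{theorem}\label{tiling}
For all $r\ge3$ and $C\ge1$ there are $\delta>0$ and $n_0$ with the following property. In a system satisfying {\rm(H1)--(H5)} with $n\ge n_0$, every divisible set $U\subseteq V\setminus B$ with $|V\setminus U|\le\delta n$ is tileable.
\end{theorem}

We may assume $C\ge4r$. Put $\alpha=1/(5r^2)$. By (H1), each part has size $\Theta(n)$. A \emph{port at $v$} is a set $P\not\ni v$ such that $P\cup\{v\}$ is a tile. Conditioning on $\phi_i(x)=v$ in (H1) and taking a union bound gives
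\begin{equation}\label{port}
\text{if $v\notin B$ and $|F|\le n/C$, then some port at $v$ avoids $F\cup B$.}
\end{equation}

\subsection{An integral absorber}

\begin{lemma}\label{avoid}
If $y\in\Lambda$ avoids $B$ and $\|y\|\le n^2$, then $y$ is a signed sum of $\Ot(\|y\|)$ tiles avoiding $B$.
\end{lemma}

\begin{proof}
Start with the signed sum from (H4). Using (H2) with $F=B$, rewrite each term as
\[
\partial x=\sum_i\bigl([\phi_i(x)]+p_i\bigr)+w-\Bigl(w+\sum_ip_i\Bigr).
\]
This is a signed sum of $O(1)$ tiles, each with at most one element of $B$, counted with multiplicity. Since $y$ avoids $B$, the terms meeting $B$ can now be paired as $([b]+p)-([b]+p')$ with $b\in B$. Using (H3) with $F=B$, replace each pair by $(w+p)-(w+p')$.
\end{proof}

A family in an abelian group is \emph{dissociated} if its subfamilies have distinct sums. Every member of a finite family is a $\{0,\pm1\}$-combination of the members of any maximal dissociated subfamily.

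\begin{lemma}\label{integral}
Let $R\subseteq V\setminus B$ with $1\le|R|\le n$. There is a list of $\Ot(|R|)$ tiles $t_j$, avoiding $B$, such that every divisible $L\subseteq R$ can be written as $\sum_jc_jt_j$ with $c_j\in\{0,\pm1\}$.
\end{lemma}

\begin{proof}
Let $Z\subseteq R$ be maximal such that its unit vectors are dissociated in $\Z^V/\Lambda$. By (H5), $|Z|\le K:=(\log n)^C$. For each $v\in R$ choose $z_v\in\{0,\pm1\}^Z$ with $[v]-z_v\in\Lambda$.

Let $Y$ be the set of vectors of $\Lambda$ that are supported on $Z$ and have all entries in $[-|R|,|R|]$. Let $Y_0$ be a maximal subset of $Y$ that is dissociated in $\Z^Z$. Counting subset sums gives
\[
2^{|Y_0|}\le(2|Y_0||R|+1)^K,
\]
so $|Y_0|=\Ot(1)$.

If $L\subseteq R$ is divisible, then $\sum_{v\in L}z_v\in Y$. Hence $L$ is a $\{0,\pm1\}$-combination of the vectors $[v]-z_v$ for $v\in R$ and the vectors of $Y_0$. These vectors have total norm at most $|R|(K+1)+|Y_0|K|R|=\Ot(|R|)$. Apply Lemma \ref{avoid} to each of them and concatenate the resulting lists.
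\end{proof}

\subsection{From the integral absorber to a real one}

We first build an absorber in a setting where vertices can be copied. A \emph{model} is an $r$-uniform hypergraph $\cH$ with a \emph{type} map $\tau:V(\cH)\to V\setminus B$ such that the multiset of types of each edge is a tile.

\begin{lemma}\label{model}
For $R$ as in Lemma \ref{integral}, there is a model $\cH$ with $\Ot(|R|)$ vertices and edges such that $R\subseteq V(\cH)$, $\tau$ is the identity on $R$, and $\cH-L$ has a perfect matching for every divisible $L\subseteq R$.
\end{lemma}

\begin{proof}
For each tile $t_j$ of Lemma \ref{integral}, create two disjoint edges of type $t_j$ on new vertices. Call these vertices and those of $R$ \emph{terminals}. Given $L=\sum_jc_jt_j$, select $1-c_j$ of the two edges for $t_j$. The terminals outside $L$ and the selected edges have type multiset
\[
(R-L)+\sum_j(1+c_j)t_j=R+\sum_jt_j,
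\]
which does not depend on $L$.

Fix a type $v$ that has $m\ge1$ terminals, and let $q\le m$ be its multiplicity in this multiset. It suffices to add $O(m\log(2m))$ vertices and edges so that the added vertices, together with any $q$ of these terminals, have a perfect matching. We use a standard monotone routing network.

Let $D\ge1$ be least with $2^D\ge m$. By \eqref{port}, fix a port $P$ at $v$ avoiding $B$. Name the terminals $z_{0,a}$ for $0\le a<m$. For $1\le h<D$ and $0\le a<m$, add a vertex $z_{h,a}$ of type $v$ and a new copy $P_{h,a}$ of $P$. Also add copies $P_{D,a}$ for $0\le a<q$. Whenever the objects involved exist, add the edges
\[
\{z_{h,a}\}\cup P_{h,a},\qquad \{z_{h,a}\}\cup P_{h+1,a},\qquad \{z_{h,a}\}\cup P_{h+1,a-2^h}.
\]
Given terminals with indices $a_0<\dots<a_{q-1}$, put
\[
a_i(h)=i+2^h\lfloor(a_i-i)/2^h\rfloor .
\]
Then $a_i(0)=a_i$, $a_i(D)=i$ and $a_i(h)-a_i(h+1)\in\{0,2^h\}$. Since $a_i-i$ is nondecreasing in $i$, the numbers $a_i(h)$ are strictly increasing in $i$. Match $z_{h,a_i(h)}$ with $P_{h+1,a_i(h+1)}$ for all $i$ and $0\le h<D$. Match each remaining $z_{h,a}$ with $1\le h<D$ to $P_{h,a}$. This is the required matching.
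\end{proof}

\begin{lemma}\label{absorber}
Let $\emptyset\ne R\subseteq U\subseteq V\setminus B$, where $|V\setminus U|\le n/(2C)$ and $|R|=O(n^{1-\alpha})$. There is a set $A\subseteq U\setminus R$ of size $\Ot(|R|)$ such that $A\cup L$ is tileable for every divisible $L\subseteq R$.
\end{lemma}

\begin{proof}
Take $\cH$ from Lemma \ref{model}. We make $\Ot(|R|)$ successive choices, each of $O(1)$ elements of $V$. At each step we forbid $V\setminus U$, all types of vertices of $\cH$, and everything already chosen. The forbidden set contains $B\cup R$ and always has size at most $n/C$.

First, for each edge $e$ of $\cH$, apply (H2) to its tile. This gives disjoint sets $W_e$ and $P_{e,z}$ for $z\in e$, where $P_{e,z}$ is a port at $\tau(z)$. Both $W_e$ and $W_e\cup\bigcup_{z\in e}P_{e,z}$ are tileable. We say that $P_{e,z}$ \emph{belongs to} $z$.

Second, for each $v\in R$, use \eqref{port} to choose one more port $P_v$ at $v$. It belongs to the vertex $v$ of $\cH$.

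Third, for each vertex $z$ of $\cH$, list the ports belonging to it as $P^1,\dots,P^d$. By (H3), choose sets $W^1,\dots,W^{d-1}$ such that $W^j\cup P^j$ and $W^j\cup P^{j+1}$ are tileable. These sets can be tiled together with all the ports except any one prescribed port $P^i$: pair $W^j$ with $P^j$ if $j<i$, and with $P^{j+1}$ if $j\ge i$.

Let $A$ be the union of all the chosen sets. Given a divisible $L\subseteq R$, take a perfect matching $M$ of $\cH-L$. For $e\in M$, tile $W_e\cup\bigcup_zP_{e,z}$. For $e\notin M$, tile $W_e$. For $v\in L$, use the tile $P_v\cup\{v\}$. We have now used exactly one port belonging to each vertex of $\cH$. The sets from the third step complete the tiling of $A\cup L$.
\end{proof}

\subsection{Covering the rest}

We use a theorem of Molloy and Reed \cite[Theorem 2]{MR}, in a special case of the form stated in \cite[Section 2]{EGJ}. \emph{For fixed $r$ and sufficiently large $\Delta$, the edges of an $r$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\Delta^{1/2}$ can be partitioned into at most $\Delta+\Delta^{1-1/(2r)}\log^5\Delta$ matchings.}

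\begin{lemma}\label{nibble}
If $\delta=\delta(r,C)>0$ is small enough, every balanced set $U'\subseteq V\setminus B$ with $|V\setminus U'|\le2\delta n$ contains disjoint tiles covering all but at most $n^{1-r\alpha}$ of its elements.
\end{lemma}

\begin{proof}
Write $|U'\cap V_a|=r_at$. Then $r_at\mu_a=1-O(\delta)$. Call $x\in X$ \emph{good} if $\partial x$ is a subset of $U'$. By (H1), for $v\in U'\cap V_{a(i)}$,
\begin{equation}\label{bad}
\Pr(x\text{ is not good}\mid\phi_i(x)=v)=O(\delta).
\end{equation}

Let $\mathcal Y$ be the space of balanced real vectors supported on $U'$. Each $y\in\mathcal Y$ is uniquely $\lambda\mathbf1_{U'}+y^\circ$, where $y^\circ$ sums to zero on each part. Here $|\lambda|\le\|y\|_\infty$ and $\|y^\circ\|_\infty\le2\|y\|_\infty$. Define
\[
\omega_y(x)=t\Bigl(\lambda+\sum_iy^\circ(\phi_i(x))\Bigr),\qquad
Ty=\E_x\bigl[\mathbf1_{x\text{ good}}\,\omega_y(x)\,\partial x\bigr].
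\]
Then $T$ is a linear map from $\mathcal Y$ to itself. Each $y^\circ(\phi_i(x))$ has mean zero. So pairwise independence gives
\[
\E_x[\omega_y(x)(\partial x)(v)]=r_at\mu_a\,y(v)\qquad(v\in U'\cap V_a).
\]
With \eqref{bad}, this yields $\|Ty-y\|_\infty=O(\delta)\|y\|_\infty$. Thus $T$ is invertible, and $y=T^{-1}\mathbf1_{U'}$ satisfies $\|y-\mathbf1_{U'}\|_\infty=O(\delta)$. In particular $0\le\omega_y\le2t$.

Give each $r$-subset $e$ of $U'$ the weight $\nu(e)=\E_x[\mathbf1_{\partial x=e}\,\omega_y(x)]$. The total weight at each vertex is $1$. By (H1), the total weight at each pair is $O(1/n)$. Keep each $e$ independently with probability $\sqrt n\,\nu(e)$. By Chernoff bounds, some outcome has all degrees within $n^{0.3}$ of $\sqrt n$ and all codegrees at most $n^{1/4}$. Apply the Molloy--Reed theorem with $\Delta=\sqrt n+n^{0.3}$. The largest of the matchings misses $\Ot(n^{1-1/(4r)})\le n^{1-r\alpha}$ vertices.
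\end{proof}

\begin{proof}[Proof of Theorem \ref{tiling}]
Take $\delta\le1/(2C)$ as in Lemma \ref{nibble}. By \eqref{port}, each $v\in U$ has $\Omega(n)$ disjoint ports in $U$. Select the elements of $U$ independently with probability $n^{-\alpha}$. By Chernoff bounds, we obtain a set of size $O(n^{1-\alpha})$ containing $\Omega(n^{1-(r-1)\alpha})$ disjoint ports at each $v\in U$. Enlarge it, by a factor of at most $r$, to a balanced set $R\subseteq U$.

Take $A$ from Lemma \ref{absorber}. The case $L=\emptyset$ shows that $A$ is tileable. Hence $U'=U\setminus(A\cup R)$ is balanced, and Lemma \ref{nibble} tiles all but at most $n^{1-r\alpha}$ of its elements. Cover these elements one at a time, using disjoint ports in $R$. This is possible because at most $rn^{1-r\alpha}=o(n^{1-(r-1)\alpha})$ elements of $R$ are ever used.

The unused set $L\subseteq R$ is obtained from $U$ by subtracting $A$ and some tiles. It is therefore divisible. A tiling of $A\cup L$ completes the tiling of $U$.
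\end{proof}

\section{Difference matrices and difference families}

Let $G$ be a group of order $n$ and let $X=G^k$. Index $r=\binom k2$ maps by the pairs $i<j$. We consider two systems.
\begin{itemize}
\item The \emph{ordered system} has a separate copy of $G$ as the part for each pair. We set $\phi_{ij}(x)=x_ix_j^{-1}$ in that copy, and $B=\emptyset$.
\item The \emph{unordered system} is defined when $G$ is cyclic or has odd order, so that each element has at most two square roots. It has one part, consisting of the classes $\{g,g^{-1}\}$. We let $\phi_{ij}(x)$ be the class of $x_ix_j^{-1}$, and $B$ the set of classes with $g^2=1$.
\end{itemize}
We verify (H1)--(H5) for both, with $C$ depending only on $k$.

\subsection{Independence and exchanges}

Let $\Omega$ be a $k$-partite graph whose vertex classes are called columns $1,\dots,k$, and let $\psi:V(\Omega)\to G$. Label an edge from $u$ in column $i$ to $u'$ in column $j>i$ by $\psi(u)\psi(u')^{-1}$, regarded as an element of the part for $ij$. The labels of any $K_k$ form a tile. So the labels of any $K_k$-decomposable subgraph form a tileable multiset.

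Prescribe $\psi$ on a set of \emph{roots}, and choose its other values independently and uniformly. Call an edge \emph{free} if at least one of its ends is not a root.

\begin{lemma}\label{free}
A free edge has any given label with probability at most $2/n$. Suppose that $\psi$ is injective on the roots of each column in the ordered system, or on all the roots in the unordered system. Then two distinct free edges have the same label with probability at most $2/n$.
\end{lemma}

\begin{proof}
For the first claim, reveal a non-root end last. The same argument proves the second claim if some non-root lies on just one of the two edges. Otherwise the edges are $zu$ and $zu'$, with $u,u'$ distinct roots. In the ordered system their labels differ. In the unordered system, equality requires $\psi(u)\psi(z)^{-1}=\psi(z)\psi(u')^{-1}$. Then $\psi(z)\psi(u')^{-1}$ is a square root of $\psi(u)\psi(u')^{-1}$, which allows at most two values of $\psi(z)$.
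\end{proof}

The variables $x_ix_j^{-1}$ are uniform and pairwise independent. In the ordered system every tile is a set. In the unordered system, the last condition of (H1) follows from Lemma \ref{free} with $\Omega=K_k$, after conditioning on the distinct values $x_i,x_j$. This proves (H1).

Fix a prime $q\ge k$, and let $\Omega$ be the complete $k$-partite graph on $[k]\times\mathbb F_q$. The graphs of the functions $i\mapsto ai+b$ form a $K_k$-decomposition $M^+$ of $\Omega$. The graphs of $i\mapsto i^2+ai+b$ form another, $M^-$. A clique of $M^+$ and a clique of $M^-$ share at most two vertices. Fix $Q\in M^+$.

For (H2), take $V(Q)$ as the roots and let $\psi$ equal $x$ there. Let $Q_{ij}\in M^-$ contain the edge $ij$ of $Q$. These cliques are distinct, and all their other edges are free. Let $p_{ij}$ consist of the labels of the free edges of $Q_{ij}$, and $w$ of the labels of the remaining cliques of $M^-$. Then $w$ is tileable. Also $w+\sum p_{ij}$ is the multiset of labels of all free edges, which is tiled by $M^+\setminus\{Q\}$. By Lemma \ref{free} and a union bound, if $C$ is large then with positive probability these labels avoid $F$ and, when $\partial x$ avoids $B$, are distinct.

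For (H3), let $\partial x=[v]+p$ and $\partial x'=[v]+p'$. Right translation preserves tiles, and in the unordered system so does permuting the entries. So we may assume that $v=\phi_{ij}(x)$, $x_i=x'_i$ and $x_j=x'_j$. Glue two copies of $\Omega$ along $Q_{ij}$. The two copies $Q^1,Q^2$ of $Q$ then share exactly the two vertices in columns $i,j$. Take their vertices as roots, with values $x$ on $Q^1$ and $x'$ on $Q^2$. Every edge outside $Q^1\cup Q^2$ is free. Let $w$ be the multiset of labels of the free edges.

Now $w+p$ is tiled by $M^-\setminus\{Q_{ij}\}$ in the first copy together with $M^+\setminus\{Q\}$ in the second. By symmetry $w+p'$ is tileable. If $[v]+p+p'$ is a set avoiding $B$, the injectivity hypothesis of Lemma \ref{free} holds. Indeed, a violation within one clique would give a label in $B$, and any other violation would give a label common to $p$ and $p'$. A union bound again finishes the proof.

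\subsection{The lattices}

Within a given part, write $\br g=[g]-[1]$. Take the alternating sum of the four tiles with $x_i\in\{g,1\}$, $x_j\in\{h^{-1},1\}$ and all other entries $1$. The contributions of all pairs other than $ij$ cancel, leaving
\begin{equation}\label{square}
\br{gh}-\br g-\br h .
\end{equation}
Hence a vector $y$ with sum zero on a single part can be reduced, by adding and subtracting $O(\|y\|)$ tiles, to a single $\br g$. Here $g$ is a product, in some order, of the elements $h^{y(h)}$. In the unordered system we use one representative $h$ of each class.

If $g$ lies in the commutator subgroup $G'$, then $\br g$ is a signed sum of $O(\log n)$ tiles. By \eqref{square}, this follows from Gallagher's observation \cite{Gal} that $g$ is a product of $O(\log n)$ commutators. To recall the proof, Frobenius' formula gives
\[
n^{2m-1}\sum_{\chi\in\operatorname{Irr}(G)}\chi(g)\chi(1)^{1-2m}
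\]
for the number of representations of $g$ as a product of $m$ commutators. Each linear character contributes $1$ to the sum. Each other character contributes at most $4^{1-m}$ in absolute value. So the sum is positive once $4^{m-1}\ge n$.

\begin{proof}[Proof of Theorem \ref{C}]
Use the ordered system. For $y\in\Z^V$, let $\pi_{ij}(y)\in G/G'$ be the product of the elements $g^{y(g)}$ over the part $ij$. We claim that $y\in\Lambda$ if and only if $y$ has the same sum $t$ on every part and there is $x\in G^k$ with $\pi_{ij}(y)=x_ix_j^{-1}G'$ for all $i<j$.

These conditions define a subgroup containing every tile. Conversely, if they hold, then $y-\partial x-(t-1)\partial(1,\dots,1)$ has sum zero and trivial $\pi_{ij}$ on each part. By the preceding discussion, $y$ is a signed sum of $O(\|y\|+\log n)$ tiles. This proves the claim and (H4). The coset of a subset of $V$ is determined by its part sizes and its values $\pi_{ij}$, which proves (H5).

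Each $\pi_{ij}(V)$ is the $|G'|$-th power of the product of all elements of $G/G'$. It is nontrivial only if $|G'|$ is odd and $G/G'$ has exactly one involution. In that case the Sylow $2$-subgroups of $G$ are nontrivial and cyclic. So if they are trivial or noncyclic, $V$ is divisible, and Theorem \ref{tiling} tiles it. The $n$ vectors $x$ of a tiling are the columns of a difference matrix.

Conversely, three rows of a difference matrix give a complete mapping of $G$. Hall and Paige \cite{HP} showed that none exists if the Sylow $2$-subgroups are nontrivial and cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Use the unordered system. We claim that $y\in\Lambda$ if and only if its sum is a multiple $rt$ of $r$ and, when $n$ is even and $k$ is odd, its sum over the nonsquare classes is even.

For necessity, let $G$ be cyclic of even order. If $x$ has $a$ nonsquare entries, then $\partial x$ has $a(k-a)$ nonsquare classes, and this is even when $k$ is odd.

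Conversely, reduce $y-t\,\partial(1,\dots,1)$ to a single $\br g$ using $O(\|y\|)$ tiles. By \eqref{square}, modulo $O(1)$ tiles we have
\[
\br{h^2}\equiv2\br h=\br h+\br{h^{-1}}\equiv0\qquad(h\in G).
\]
If $n$ or $k$ is odd, then $g$ is a square and we are done. If $k$ is even, combine $2\br g\equiv0$ with
\[
(k-1)\br g=\partial(g,1,\dots,1)-\partial(1,\dots,1).
\]
This proves the claim, together with (H4) and (H5).

Let $U$ be the set of classes contained in $S$. The conditions of Theorem \ref{B} say exactly that $U$ is divisible, and the required families correspond to tilings of $U$. Apply Theorem \ref{tiling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For part 2, $n$ is odd and we take $S=G\setminus\{1\}$. Taking all translates of the blocks gives the systems in part 1 with $n\equiv1\pmod{k(k-1)}$.

If $n\equiv k\pmod{k(k-1)}$, let $H\le\Z_n$ have order $k$. Since $n$ and $k$ have the same parity, Theorem \ref{B} applies to $S=\Z_n\setminus H$. Take the translates of the resulting blocks and the cosets of $H$. Necessity in part 1 is classical: a block with nontrivial stabilizer must be a coset of the subgroup of order $k$, and each other orbit accounts for $k(k-1)$ differences.

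For part 3, an involution cannot occur just once as a difference. So there are $N=\lfloor(n-1)/2\rfloor$ usable classes, and a code has at most $\lfloor N/r\rfloor=\lfloor(n-1)/(k(k-1))\rfloor$ members. Omit $N-r\lfloor N/r\rfloor$ classes and apply Theorem \ref{B}. If at least one class is omitted, we can choose the omitted classes to satisfy the parity condition. A difficulty therefore arises only for odd $k$ and $n\equiv2\pmod{k(k-1)}$. In that case there are $\lfloor n/4\rfloor$ usable nonsquare classes, so the bound fails exactly when $n\equiv4,6\pmod8$. Omitting $r$ suitable classes then gives a code with one member fewer.
\end{proof}

\section{Linear systems}

Let $X,G,\ell_1,\dots,\ell_r$ be as in Theorem \ref{D}. Factoring out the common kernel, we may assume $|X|\le n^r$. The \emph{plain system} has a separate copy of $G$ for each $i$, with $\phi_i=\ell_i$ and $B=\emptyset$.

We treat the \emph{starter system} at the same time. Here $n$ is odd and $X=G^{k+1}$, with elements $(d,c_1,\dots,c_k)$. Put $c_0=0$. The forms and parts are as follows.
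\[
\begin{array}{lll}
\text{forms}&\text{part}&\\ \hline
d&D=G/\pm&\\
c_a+d,\ \ c_a-d&P_a=G&(1\le a\le k)\\
c_a-c_b&S_{ab}=G/\pm&(0\le b<a\le k)
\end{array}
\]
The parts are disjoint copies, $\phi_i(x)$ is the image of $\ell_i(x)$ in its part, and $B$ consists of the zero classes of the parts $G/\pm$. Any two of the forms have a $2\times2$ minor in $\{\pm1,\pm2\}$, so they are jointly onto $G^2$. We use three further properties, all immediate.
\begin{itemize}
\item[(a)] The tile $\partial x$ is a set unless $d=0$, in which case it meets $B$.
\item[(b)] Replacing $d$ by $-d$ preserves $\partial x$ and swaps the two forms of each part $P_a$.
\item[(c)] If $\ell_i,\ell_j$ have the same part, possibly with $i=j$, then each of $\ell_i\pm\ell_j$ is zero or equals $\pm2\ell_m$ for some $m$.
\end{itemize}
Both systems satisfy (H1); for the starter system use (a).

\subsection{Exchanges}

Choose $h_i\in\ker\ell_i$ independently and uniformly, and put $h_S=\sum_{i\in S}h_i$. For $i\ne j$ the map $\ell_i$ sends $\ker\ell_j$ onto $G$. Thus $\ell_i(h_S)$ is zero if $S\subseteq\{i\}$ and is uniform otherwise.

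\begin{lemma}\label{collision}
Let $x,x'\in X$ and $\epsilon,\epsilon'\in\{\pm1\}$, with $\epsilon=\epsilon'=1$ in the plain system. Let $i\notin S$ and $i'\notin S'$. If $S\ne S'$ or $\phi_i(x)\ne\phi_{i'}(x')$, then
\[
\Pr\bigl(\phi_i(x+\epsilon h_S)=\phi_{i'}(x'+\epsilon'h_{S'})\bigr)\le2/n.
\]
\end{lemma}

\begin{proof}
If $S\ne S'$, reveal last some $h_m$ with $m$ in exactly one of the two sets. Now let $S=S'$. We may assume that $i,i'$ have the same part. Equality means that
\[
\ell_i(x)-\eta\ell_{i'}(x')+(\epsilon\ell_i-\eta\epsilon'\ell_{i'})(h_S)=0,
\]
where $\eta=1$, or $\eta\in\{\pm1\}$ if the part is $G/\pm$. By assumption $\ell_i(x)-\eta\ell_{i'}(x')\ne0$. The last term is zero in the plain system. In the starter system it is identically zero or uniform, by (c).
\end{proof}

For (H2), note that $\phi_i(x+h_S)$ does not depend on whether $i\in S$. Therefore
\begin{equation}\label{cube}
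\sum_{|S|\text{ odd}}\partial(x+h_S)=\sum_{|S|\text{ even}}\partial(x+h_S)=\sum_i\ \sum_{S\subseteq[r]\setminus\{i\}}[\phi_i(x+h_S)].
\end{equation}
Set $p_i=\partial(x+h_i)-[\phi_i(x)]$, and let $w$ be the sum of the tiles $\partial(x+h_S)$ with $|S|\ge3$ odd. Then $w+\sum_ip_i$ is the sum of those with $|S|\ge2$ even. It also equals the sum of the terms with $S\ne\emptyset$ on the right of \eqref{cube}. Each such term lies in $F$ with probability at most $2/C$. If $\partial x$ avoids $B$, it is a set, and Lemma \ref{collision} bounds the probability that two terms coincide. A union bound proves (H2).

For (H3), let $\partial x=[v]+p$ and $\partial x'=[v]+p'$. Using (b) if necessary, assume $\phi_j(x)=\phi_j(x')=v$ for some $j$. Write $\ell_j(x')=\epsilon\ell_j(x)$ with $\epsilon=\pm1$, where $\epsilon=1$ unless the part of $j$ is $G/\pm$. Then $\phi_j(x+h_S)=\phi_j(x'+\epsilon h_S)$ for all $S$. Put
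\[
w=\sum_{\emptyset\ne S\subseteq[r]\setminus\{j\}}\Bigl([\phi_j(x+h_S)]+\sum_{i\notin S\cup\{j\}}\bigl([\phi_i(x+h_S)]+[\phi_i(x'+\epsilon h_S)]\bigr)\Bigr).
\]
With $S$ ranging over the nonempty subsets of $[r]\setminus\{j\}$, we have
\[
w+p=\sum_{|S|\text{ odd}}\partial(x+h_S)+\sum_{|S|\text{ even}}\partial(x'+\epsilon h_S).
\]
Exchanging odd and even gives $w+p'$. If $[v]+p+p'$ is a set, Lemma \ref{collision} applies to every two terms of $w$. A union bound proves (H3).

\subsection{Short integral solutions}

In this subsection we write groups multiplicatively. A \emph{$j$-cube} in the integral group ring of an abelian group is an element $g(g_1-1)\cdots(g_j-1)$, where $g,g_1,\dots,g_j$ are group elements. The $j$-cubes additively generate the $j$-th power of the augmentation ideal.

\begin{lemma}\label{ring}
Fix $s\ge1$. Let $H$ be an abelian group of order $n^{O(1)}$, and let $I$ be the augmentation ideal of $\Z[H]$.
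\begin{enumerate}
\item Every element of $I$ is congruent modulo $I^s$ to an element of norm $\Ot(1)$.
\item Every $y\in I^s$ with $\|y\|\le n^3$ is a signed sum of $\Ot(\|y\|)$ $s$-cubes.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=\Gamma/\langle x_1^{n_1},\dots,x_\rho^{n_\rho}\rangle$, where $\Gamma$ is free abelian on $x_1,\dots,x_\rho$ and $\rho=O(\log n)$. Let $J$ be the augmentation ideal of $\Z[\Gamma]$. For a sequence $\mathbf a=(a_1\le\dots\le a_j)$ of indices and $c\in\Z$, put
\[
q_{\mathbf a}(c)=(x_{a_1}^c-1)(x_{a_2}-1)\cdots(x_{a_j}-1).
\]
The elements $q_{\mathbf a}(1)$ with $\mathbf a$ of length $j$ form a $\Z$-basis of $J^j/J^{j+1}$. Also $q_{\mathbf a}(c)\equiv c\,q_{\mathbf a}(1)\pmod{J^{j+1}}$. Working upwards in degree, we see that each element of $J$ is congruent modulo $J^s$ to a \emph{normal form}
\[
\sum_{1\le\operatorname{length}(\mathbf a)<s}q_{\mathbf a}(c_{\mathbf a}).
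\]
A normal form has norm $\Ot(1)$. Projecting to $\Z[H]$ proves part 1.

For part 2, assume $y\ne0$. Call an integer \emph{moderate} if it has $\Ot(1)$ binary digits. We use the basis of $\Z[\Gamma]/J^s$ consisting of $1$ and the $q_{\mathbf a}(1)$ of length less than $s$. The coordinates of a group element are products of binomial coefficients of bounded degree in its exponents. Consequently, an element of $J$ with moderate coordinates has a normal form with moderate $c_{\mathbf a}$.

\emph{Step 1: a short lift of $y$ to $J^s$.} Lift $y$ to $y_0\in\Z[\Gamma]$ of the same norm, with all exponents in $[0,|H|)$. Since $y\in I^s$, there are $u_a\in\Z[\Gamma]$ with
\[
y_0\equiv\sum_a(x_a^{n_a}-1)u_a\pmod{J^s}.
\]
In coordinates, this is a linear Diophantine system with $\Ot(1)$ equations and unknowns and with moderate coefficients. A solvable linear Diophantine system has a solution whose bit length is polynomial in that of the system \cite[Chapter 5]{Sch}. So the $u_a$ can be taken to have moderate coordinates.

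Let $e_a$ be the augmentation of $u_a$. Then
\[
(x_a^{n_a}-1)u_a=(x_a^{n_ae_a}-1)+(x_a^{n_a}-1)u'_a,
\]
where $u'_a\in J$ has moderate coordinates. Replace each $u'_a$ by its normal form, and subtract the resulting right-hand sides from $y_0$. This gives a lift $\tilde y\in J^s$ of $y$ with norm $\|y\|+\Ot(1)$ and moderate exponents.

\emph{Step 2: raising the degree.} Since $\tilde y\in J$, it is a signed sum of at most $\|\tilde y\|$ $1$-cubes $g-1$. Suppose that $1\le j<s$ and that $\tilde y$ is a signed sum of $\Ot(\|y\|)$ $j$-cubes with moderate exponents. We prove the same for $j+1$.

Adding or subtracting one $(j+1)$-cube is a \emph{move}. One move removes the initial factor $g$ from a $j$-cube. One move splits a factor $gh-1$ into $(g-1)+(h-1)$, or performs the reverse merge. In particular, one move replaces a factor $-(g-1)$ by $g^{-1}-1$.

Two moves thus replace a pair of factors $(g-1)(h^2-1)$ by $(g^2-1)(h-1)$. More generally, $O(\log(|e|+2))$ moves replace $(g-1)(h^e-1)$ by $(g^e-1)(h-1)$. For positive even $e$, pass to $(g^2-1)(h^{e/2}-1)$ and use induction. For positive odd $e$, split off one copy of $(g-1)(h-1)$, treat $e-1$, and merge. Negative $e$ needs two more moves, and $e=0$ is trivial.

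Apply these operations to each $j$-cube in the sum. Remove its initial factor, split each other factor along the generators, and transfer all exponents to the factor of least index. In $\Ot(1)$ moves the cube becomes a sum of at most $\rho^j$ terms $q_{\mathbf a}(c)$. Then merge all terms with the same $\mathbf a$. After $\Ot(\|y\|)$ moves in total, all with moderate exponents, we reach $\sum_{\mathbf a}q_{\mathbf a}(c_{\mathbf a})$, summed over sequences of length $j$.

This element lies in $J^{j+1}$, because $\tilde y$ does. Hence every $c_{\mathbf a}$ is zero, and the element itself is zero. The moves therefore express $\tilde y$ as the required sum of $(j+1)$-cubes. Continue to degree $s$ and project to $\Z[H]$.
\end{proof}

We now verify (H4) and (H5) for both systems. Put $s=r-1$, and let $I$ be the augmentation ideal of $\Z[G]$. The forms induce a linear map $\tilde\partial:\Z[X]\to\Z[G]^r$. We have $\partial=\pi\tilde\partial$, where $\pi:\Z[G]^r\to\Z^V$ sends each coordinate to its part.

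Consider an $s$-cube $g\prod_{i\ne j}(g_i-1)$ placed in coordinate $j$. Choose $x\in X$ and $h_i\in\ker\ell_i$ with $\ell_j(x)=g$ and $\ell_j(h_i)=g_i$. Then
\begin{equation}\label{cubetile}
\tilde\partial\Bigl(x\prod_{i\ne j}(h_i-1)\Bigr)
\end{equation}
is this cube in coordinate $j$ and zero elsewhere. So the image of the cube under $\pi$ is a signed sum of $2^s$ tiles. In particular, $\pi$ maps $(I^s)^{\oplus r}$ into $\Lambda$.

A subset of $V$ lifts to an $r$-tuple of subsets of $G$. By Lemma \ref{ring}(1), each of these is congruent modulo $I^s$ to an integer in $[0,n]$ plus an element of norm $\Ot(1)$. There are $2^{\Ot(1)}$ possibilities, which proves (H5).

For (H4), note that $\pi$ is the identity in the plain system. In the starter system, $\ker\pi$ is the sum of the images of $O(1)$ maps $\kappa:\Z[G]\to\Z[G]^r$ of two kinds. For a part $P_a$, the map places $u$ and $-u$ in the two corresponding coordinates. For a part $G/\pm$, it places $u-\bar u$ in the corresponding coordinate, where the bar is induced by inversion.

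Lift a nonzero $y\in\Lambda$ to $\tilde y\in\Z[G]^r$ of the same norm, and write
\[
\tilde y=\tilde\partial u+\sum_\kappa\kappa(u_\kappa).
\]
Comparing coefficient sums shows that $u$, and each $u_\kappa$ of the first kind, has augmentation $O(\|y\|)$. Each $u_\kappa$ of the second kind can be given augmentation zero, since $\kappa(1)=0$. Apply Lemma \ref{ring}(1) to $X$ and $G$. It gives elements $u',u'_\kappa$ of norm $\Ot(\|y\|)$ that are congruent to $u,u_\kappa$ modulo the $s$-th powers of the respective augmentation ideals. Then
\[
z=\tilde y-\tilde\partial u'-\sum_\kappa\kappa(u'_\kappa)
\]
lies in $(I^s)^{\oplus r}$ and has norm $\Ot(\|y\|)$. By Lemma \ref{ring}(2) and \eqref{cubetile}, $y=\partial u'+\pi z$ is a signed sum of $\Ot(\|y\|)$ tiles. This proves (H4).

\begin{proof}[Proof of Theorem \ref{D}]
In the plain system, the first condition says that $V$ is tileable. The second says that every homomorphism $\Z^V/\Lambda\to\Q/\Z$ vanishes on the class of $V$, which is equivalent to $V\in\Lambda$. Theorem \ref{tiling} gives the equivalence. By \eqref{cubetile}, each $f_i$ vanishes on all $(r-1)$-cubes. This is the definition of a polynomial map of degree at most $r-2$.
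\end{proof}

\section{Orthogonal and skew starters}

We prove Theorem \ref{A} using the starter system, in additive notation. Let $U_0$ be $V$ with the zero element of each part removed. Given a tiling of $U_0$, the pairs $\{c_a+d,c_a-d\}$ form a skew starter for each $a$, since their differences are $\pm2d$ and their sums are $2c_a$. The translation between corresponding pairs of starters $b$ and $a$ is $c_a-c_b$, so these starters are pairwise orthogonal. For $k=1$, every skew starter arises in this way.

\paragraph{The class of $U_0$.}
On each part consider the function $G\to\Z^V/\Lambda$ that sends $g$ to the class of $[g]-[0]$. Call these functions $f$ on $D$, $f_a$ on $P_a$, and $f_{ab}$ on $S_{ab}$. They vanish at zero, and $f$ and the $f_{ab}$ are even. By \eqref{cubetile}, their values lie in images of $I/I^s$. Each $I^j/I^{j+1}$ with $j\ge1$ is annihilated by $n$, so all the values lie in a finite subgroup of odd order. Since $\partial x-\partial0\in\Lambda$,
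\begin{equation}\label{relation}
f(d)+\sum_a\bigl(f_a(c_a+d)+f_a(c_a-d)\bigr)+\sum_{b<a}f_{ab}(c_a-c_b)=0.
\end{equation}

For $b\ge1$, differencing \eqref{relation} in both $c_a$ and $c_b$ shows that $f_{ab}$ is additive. It is also even, so it is zero. Setting all variables except $c_a$ to zero gives $f_{a0}=-2f_a$, so $f_a$ is even. Setting all the $c_a$ to zero then gives $f=-2\sum_af_a$. Finally, keeping only $c_a$ and $d$ gives
\[
f_a(c+d)+f_a(c-d)=2f_a(c)+2f_a(d).
\]
By polarization, $f_a(g)=\beta_a(g,g)$ for the symmetric biadditive map $\beta_a(g,h)=\frac14(f_a(g+h)-f_a(g-h))$.

Put $\sigma_a=\sum_{g\in G}f_a(g)$. In the class of $U_0-\frac{n-1}2\,\partial0$, the part $D$ contributes $-\sum_a\sigma_a$, the part $P_a$ contributes $\sigma_a$, and $S_{a0}$ contributes $-\sigma_a$. Thus
\begin{equation}\label{class}
\text{the class of $U_0$ in $\Z^V/\Lambda$ is }-\sum_a\sigma_a.
\end{equation}

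Write $G$ as a direct sum of cyclic groups $\langle g_j\rangle$ of prime-power orders $n_j$. When we expand $\sigma_a$, the mixed terms vanish, because the elements of each $\langle g_j\rangle$ sum to zero. Hence
\begin{equation}\label{sigma}
\sigma_a=\sum_j\frac n{n_j}\cdot\frac{n_j(n_j-1)(2n_j-1)}6\,\beta_a(g_j,g_j).
\end{equation}
The $j$-th coefficient is divisible by $n_j$ if $3\nmid n_j$ or $3\mid n/n_j$, and then the $j$-th term vanishes. So if the Sylow $3$-subgroup is trivial or noncyclic, $U_0$ is divisible. Theorem \ref{tiling} then gives $k$ pairwise orthogonal skew starters.

\paragraph{A nontrivial cyclic Sylow $3$-subgroup.}
Let this subgroup be $\langle\gamma\rangle$, of order $m$. Let $\chi:G\to\Z_m$ be the projection with $\chi(\gamma)=1$. Put
\[
u=\frac m3\gamma,\qquad\lambda=\frac nm\cdot\frac{(m-1)(2m-1)}2 .
\]
Then $3\nmid\lambda$. By \eqref{sigma}, $\sigma_a=\lambda\beta_a(u,\gamma)$. Since $u$ has order $3$, we also have $3\beta_a(u,\gamma)=0$ and $\beta_a(u,g)=\chi(g)\beta_a(u,\gamma)$.

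To see that there is no skew starter, take $k=1$. Give $g\in P_1$ the weight $\chi(g)^2\in\Z_m$, and give the class of $g$ in $D$ or $S_{10}$ the weight $-2\chi(g)^2$. Every tile has weight zero, whereas $U_0$ has weight $-\lambda m/3\ne0$.

It remains to construct $k$ orthogonal strong starters. We do so by placing two tiles in advance. Choose distinct $c_1,\dots,c_k\in G\setminus\{0,-u\}$ with
\[
2\chi(2c_a+u)\equiv\lambda\pmod3.
\]
One third of the elements of $G$ satisfy this congruence. Put $z_a=c_a+u$, and note that $z_a\notin\{0,c_a,-c_a\}$. Choose nonzero $d,d'$ with $d'\ne\pm d$ such that, for each $a$, the four elements $c_a\pm d$ and $-c_a\pm d'$ are distinct and nonzero. Only $O(k)$ values are excluded at each choice. Set
\[
x=(d,c_1,\dots,c_k),\qquad x'=(d',-c_1,\dots,-c_k).
\]
The tiles $\partial x,\partial x'$ are subsets of $U_0$. They agree on each part $S_{ab}$ and are disjoint elsewhere.

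Obtain $U$ from $U_0$ by deleting the elements of these two tiles, the class of $z_a$ in each $S_{a0}$, and one further class in each $S_{ab}$ with $b\ge1$. The vector $U-U_0+\partial x+\partial x'$ equals $[c_a]-[z_a]$ on $S_{a0}$. It has sum zero on each $S_{ab}$ with $b\ge1$, and vanishes on the other parts. By \eqref{class} and the formulas for the $f_{ab}$, the class of $U$ is
\[
\sum_a\bigl(-\sigma_a+2f_a(z_a)-2f_a(c_a)\bigr)
=\sum_a\bigl(-\lambda\beta_a(u,\gamma)+2\beta_a(u,2c_a+u)\bigr)=0.
\]
By Theorem \ref{tiling}, $U$ is tileable.

Add $x$ and $x'$ to the points of $X$ given by a tiling of $U$. The resulting $(n-1)/2$ points cover every nonzero element of $D$ and of each $P_a$ exactly once, so they give $k$ starters. For $0\le b<a\le k$, the values of $c_a-c_b$ on these points are nonzero and distinct. Indeed, only $x$ and $x'$ share a class in $S_{ab}$, and they take opposite values. The cases $b=0$ show that the starters are strong, and the cases $b\ge1$ show that they are pairwise orthogonal. This proves Theorem \ref{A}.\qed

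\end{document}
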